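\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title{A transport criterion for Poisson process convergence with applications to Voronoi tessellations of Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a criterion for the convergence of extreme values to a Poisson process, up to a random shift, that needs neither decay of correlations nor tail asymptotics. It is applied to the largest and the smallest inradii and circumscribed radii of the Voronoi tessellation generated by an inhomogeneous Coulomb gas. In every dimension $d\ge2$ and at every temperature, we prove laws of large numbers for all four extremes and show that their normalized spacings converge to independent exponential random variables.
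\end{abstract}

\section{Introduction and main results}

Let $T_1>T_2>\dots$ be the points of a Poisson process on $\R$ with intensity $e^{-x}dx$. The vector $(T_1,\dots,T_{k+1})$ has the density
\begin{equation}\label{eq:density}
\exp\big(-x_1-\dots-x_{k+1}-e^{-x_{k+1}}\big),\qquad x_1>\dots>x_{k+1}.
\end{equation}
Moving the $k$ largest points by $s_1,\dots,s_k$, without changing the order, therefore multiplies the density by $e^{-(s_1+\dots+s_k)}$. This property determines the process up to a random translation. We use an asymptotic form of it to obtain limit laws for the extreme cells of Voronoi tessellations generated by Coulomb gases.

Our starting point is the work of Pianoforte and Schulte \cite{PS}. They characterize Poisson process convergence by the effect of \emph{adding} a point, and they use this to extend results of Calka and Chenavier \cite{CC} on extreme radii to inhomogeneous Poisson--Voronoi tessellations. To apply their criterion, or Stein's method, one must know the expected number of exceedances and show that distant exceedances are almost independent. This has been done for Poisson input \cite{BSY,Otto1}, for Gibbs processes in a subcritical regime \cite{LO} and for determinantal processes \cite{Otto2}. For a Coulomb gas at general temperature neither ingredient is available. The interaction has infinite range, uniqueness of the local limit is unknown, and the gas is expected to freeze at low temperature. We avoid these problems by \emph{moving} extreme values that are already present, which is a much smaller perturbation than creating new ones.

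For each $n\in\N$ let $T_{n,1}\ge T_{n,2}\ge\dots$ be random variables with values in $[-\infty,\infty)$ on a probability space $\Omega_n$.

\begin{theorem}\label{thm:crit}
Assume that for all $k\in\N$ and $s\in\R^k$ there are numbers $\varepsilon_n\to0$, events $G_n\subset\{T_{n,1}>\dots>T_{n,k+1}>-\infty\}$ with $\BP(G_n)\to1$, and measurable maps
$$
\Phi_n:G_n\cap\{T_{n,1}+s_1>\dots>T_{n,k}+s_k>T_{n,k+1}\}\to\Omega_n
$$
such that
\begin{gather}
T_{n,j}\circ\Phi_n=T_{n,j}+s_j\ \text{ for } j\le k,\qquad T_{n,k+1}\circ\Phi_n=T_{n,k+1},\label{eq:shift}\\
\BP(\Phi_n^{-1}(A))\le(e^{s_1+\dots+s_k}+\varepsilon_n)\,\BP(A)\quad\text{for all events }A.\label{eq:cost}
\end{gather}
Then the following statements hold.
\begin{itemize}
\item[(i)] The variables $j(T_{n,j}-T_{n,j+1})$, $j\in\N$, converge jointly in distribution to independent standard exponential variables.
\item[(ii)] There is a sequence $k_n\to\infty$ such that, with $a_n=T_{n,k_n+1}+\log k_n$, the point process $\sum_j\delta_{T_{n,j}-a_n}$ converges in distribution to a Poisson process with intensity $e^{-x}dx$, and $T_{n,1}-a_n$ converges to the standard Gumbel law.
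\item[(iii)] If $(T_{n,j}-c_n)_{j\in\N}$ converges in distribution in $\R^\N$ for some deterministic $c_n$, the limit has the law of $(T_j+Z)_{j\in\N}$ with $Z$ independent of $(T_j)_{j\in\N}$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:jac}
Suppose that $\Omega_n$ is a Euclidean space with probability density $p_n$. Then \eqref{eq:cost} holds if $\Phi_n$ is injective, changes volume by a factor $J_n$, and $J_n\cdot(p_n\circ\Phi_n)/p_n\to e^{-(s_1+\dots+s_k)}$ uniformly on its domain.
\end{remark}

Our main results are the applications in Section \ref{sec:app}, Theorems \ref{thm:large} and \ref{thm:small}. They concern a Coulomb gas of $N$ particles in $\R^d$, $d\ge2$, at an arbitrary inverse temperature $\beta>0$, observed in a window in the bulk. The gas is scaled so that neighbouring particles are at distance of order one. Let $r_1,r_2,\dots$ be the successive extreme inradii or circumscribed radii, each group of adjacent extreme cells being counted once.

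In Subsection \ref{sec:large} we show that the largest circumscribed radius, and twice the largest inradius, are asymptotic to $(\alpha^{-1}\log N)^{1/(d+2)}$ with an explicit constant $\alpha$. These two quantities are the radius of the largest hole and the largest nearest neighbour distance. Moreover, the hypothesis of Theorem \ref{thm:crit} holds. In particular,
\begin{equation}\label{eq:introlarge}
\Big(j\,(d+2)(\log N)\log\frac{r_j}{r_{j+1}}\Big)_{j\in\N}\xrightarrow{d}(E_j)_{j\in\N}
\end{equation}
with independent standard exponential variables $E_j$. Neither the temperature nor the confining potential appears in \eqref{eq:introlarge}. In Subsection \ref{sec:small} we treat the smallest radii and obtain
\begin{equation}\label{eq:introsmall}
\Big(j\,\gamma_N\log\frac{r_{j+1}}{r_j}\Big)_{j\in\N}\xrightarrow{d}(E_j)_{j\in\N}.
\end{equation}
Here $\gamma_N=(d-2)\log N$ for $d\ge3$. In the plane, $\gamma_N=2+\beta$ for inradii and $\gamma_N=6+6\beta$ for circumscribed radii. This covers all four extremes considered for Poisson input in \cite{CC}.

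\begin{remark}
The limits \eqref{eq:introlarge} and \eqref{eq:introsmall} involve no unknown quantity, but the centering $a_N$ in the Poisson and Gumbel limits is random. We show that $a_N/\log N\to1$ in probability. We do not show that $a_N$ can be replaced by a deterministic sequence. That would be a self-averaging property, which could fail at a temperature where two phases coexist.
\end{remark}

To our knowledge, limit laws for extremes of Coulomb gases in dimension $d\ge2$ were previously confined to the determinantal case $d=2$, $\beta=2$, where deterministic normalizations are available. Poisson limits for the smallest distances are due to Shi and Jiang \cite{SJ} and Charlier \cite{Ch}. Large nearest neighbour balls of the infinite Ginibre process are treated in \cite{Otto2}. Laws of large numbers for the largest hole in the spherical ensemble and the largest gap in the Ginibre ensemble are proved in \cite{AZ} and \cite{LoO}. For general $\beta$ and $d$, Thoma \cite{Th} determined the order of the smallest distances and proved tightness, and the local laws of Armstrong and Serfaty \cite{AS} bound the size of holes from above. The electrostatic cost of a hole, which gives the constant $\alpha$, goes back to the physics literature; see \cite{JLM}. For the related extreme gaps of one-dimensional log-gases we refer to \cite{BB,FW}.

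Several of our tools have predecessors. The characterization of mixed Poisson processes by their behaviour under displacements of points is classical, see \cite{AKR}, and so is the description of extreme values by their spacings \cite{We}. Changes of variables are a standard tool for linear statistics of Coulomb gases \cite{BBNY,LS}, and local conditioning combined with an obstacle problem appears in \cite{BBNY}. The smearing of particles is the isotropic averaging of \cite{Th}. The only results on Coulomb gases that we use without proof are the macroscopic ones recalled at the start of Section \ref{sec:app}.

\section{Proof of the criterion}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Fix $t_1,\dots,t_k\ge0$ and put $s_j=t_j+\dots+t_k$, so that $\sum_js_j=\sum_jjt_j$. For a Borel set $B\subset\R$ let
$$
A'=\{T_{n,k+1}\in B\},\qquad A=A'\cap\{T_{n,j}-T_{n,j+1}>t_j\text{ for all }j\le k\}.
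$$
Outside an event of vanishing probability, the map belonging to $s$ sends $A'$ into $A$, and the map belonging to $-s$ sends $A$ into $A'$. Two applications of \eqref{eq:cost} give, uniformly in $B$,
\begin{equation}\label{eq:factor}
\BP(A)=e^{-\sum_jjt_j}\,\BP(A')+o(1).
\end{equation}
The choice $B=\R$ proves (i).

By \eqref{eq:density}, the spacings of $(T_j)$ have the law found in (i). Hence, for fixed $k$, the vector $(T_{n,j}-T_{n,k+1}-\log k)_{j\le k}$ converges in distribution to $(T_j-T_{k+1}-\log k)_{j\le k}$. Since $T_{k+1}+\log k\to0$ almost surely, a diagonal argument yields $k_n\to\infty$ such that $a_n$ is finite with probability tending to one and $(T_{n,j}-a_n)_j\xrightarrow{d}(T_j)_j$. As $T_j\to-\infty$, this implies (ii).

Let $(Y_j)$ be the limit in (iii) and $D_j=Y_j-Y_{j+1}$. By (i), the series $\sum_j(D_j-1/j)$ converges almost surely, so that $Z=\lim_k(Y_{k+1}+\log k)$ exists. By \eqref{eq:factor}, $Y_{k+1}$ is independent of $(D_1,\dots,D_k)$. Hence $Z$ is independent of all the $D_j$. Finally, $Y_j-Z=\lim_k(D_j+\dots+D_k-\log k)$, and the same formula expresses $T_j$ through the spacings of the Poisson process.
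\end{proof}

\section{Applications}\label{sec:app}

Let $d\ge2$ and $\beta>0$. We write $B(x,r)$ for an open ball, $\omega_d$ for the volume of the unit ball and $|D|$ for the volume of $D$. Let $g(x)=-\log|x|$ if $d=2$ and $g(x)=|x|^{2-d}$ if $d\ge3$. Then $-\Delta g=c_d\delta_0$, where $c_2=2\pi$ and $c_d=d(d-2)\omega_d$ for $d\ge3$. Put $I(\kappa)=\iint g(x-y)\,\kappa(dx)\kappa(dy)$.

Let $V\in C^2(\R^d)$ satisfy $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. The Coulomb gas is the random vector $(x_1,\dots,x_N)\in(\R^d)^N$ with density proportional to
$$
\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\beta N^{2/d}\sum_iV(N^{-1/d}x_i)\Big).
$$
We use the following standard facts; see \cite{CGZ} and \cite[Chapter 2]{Se}. The empirical measure $\mu_N$ of the points $N^{-1/d}x_i$ converges weakly, in probability, to the probability measure $\mu$ that minimizes $\frac12I(\mu)+\int V\,d\mu$. The function $g*\mu+V$ is almost everywhere constant on the support of $\mu$. In the interior of the support, $\mu$ therefore has the density $f=\Delta V/c_d$.

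We fix a compact convex set $W$ with non-empty interior that lies in the interior of the support of $\mu$, and we assume $f_{\min}:=\min_Wf>0$.

The inradius of a Voronoi cell is the radius of the largest ball around the nucleus that the cell contains. The circumscribed radius is that of the smallest closed ball around the nucleus that contains the cell. Fix one of the two and denote it by $r(x)$ for the cell with nucleus $x$. We go through the nuclei in $N^{1/d}W$ in order of decreasing radius (Subsection \ref{sec:large}) or increasing radius (Subsection \ref{sec:small}), breaking ties by label. A nucleus $x$ is \emph{discarded} if the closure of $B(x,2r(x))$ meets the corresponding closed ball of a nucleus retained earlier. Otherwise it is \emph{retained}. The radii of the retained nuclei are $r_1,r_2,\dots$. The variables $T_{N,j}$ below are set to $-\infty$ if $r_j$ does not exist or if a nucleus in the window has an unbounded cell.

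We write w.h.p.\ for ``with probability tending to one''. The constants $c,C>0$ do not depend on $N$ and may change from line to line.

\subsection{Relocating particles of a Coulomb gas}\label{sec:reloc}

All proofs are carried out in the coordinates $y_i=x_i/\ell$, with the notation
$$
\ell=(\log N)^{1/(d+2)},\qquad m=\ell^{-d},\qquad L=N^{1/d}/\ell,\qquad b=\beta\log N.
$$
Note that $1/m$ and $bm=\beta\ell^2$ are $o(\log N)$, and that $bm^2=\beta\ell^{2-d}$. The density of $y=(y_1,\dots,y_N)$ is proportional to $e^{-bH(y)}$, where
$$
H(y)=m^2\sum_{i<j}g(y_i-y_j)+m\sum_iU(y_i),\qquad U=L^2V(\cdot/L).
$$
Let $n(D)$ be the number of particles in $D$. For a set $K$ of labels put
$$
\nu=m\sum_i\delta_{y_i},\qquad h=g*\nu+U,\qquad h_K=h-m\sum_{i\in K}g(\cdot-y_i).
$$
Choose $\delta,f_0>0$ such that the closed $4\delta$-neighbourhood of $W$ lies in the interior of the support of $\mu$ and $f\ge f_0$ there. Let $W^0=LW$, and let $W^j$ be its $j\delta L$-neighbourhood. The second derivatives of $U$ are bounded on $W^4$.

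Let $D$ be a bounded set of positive volume. Let $y'$ arise from $y$ by replacing the particles $y_K=(y_i)_{i\in K}$ by independent uniform points of $D$, and let $\BE'$ be the expectation over these points. Exchanging the integration variables $y_K$ and $y'_K$ gives, for measurable $F\ge0$,
\begin{equation}\label{eq:swap}
\BE\Big[\one\{y_K\in D^K\}\,\BE'\big[F(y,y')e^{b(H(y)-H(y'))}\big]\Big]
=\BE\Big[\one\{y_K\in D^K\}\,\BE' F(y',y)\Big].
\end{equation}
This identity takes the place of the Mecke formula. Define $\Lambda(D)$ by
$$
e^{b\Lambda(D)}=2^{-n(D)}\sum_{K:\,y_K\in D^K}\BE'e^{b(H(y)-H(y'))}.
$$
If an event $A$ is unaffected by moving particles within $D$, then \eqref{eq:swap} yields $\BE[\one_Ae^{b\Lambda(D)}]=\BP(A)$. Hence
\begin{equation}\label{eq:markov}
\BP(A,\ \beta\Lambda(D)>t)\le N^{-t}\,\BP(A).
\end{equation}
For fixed $R,\varepsilon>0$, a union bound shows that w.h.p., for all $z\in\Z^d\cap W^1$,
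\begin{equation}\label{eq:sharp}
\beta\Lambda(B(z,R))\le
\begin{cases}1-1/d+\varepsilon&\text{if }\operatorname{dist}(z,\partial W^0)\le R,\\ 1+\varepsilon&\text{otherwise.}\end{cases}
\end{equation}

A \emph{relocation in $D$} replaces a set $K$ of particles in $D$ by random points $Y_i\in D$, $i\in K$, having a joint density. Both $K$ and this density may depend on $y$. The \emph{gain} is the mean decrease of $H$,
\begin{equation}\label{eq:gain}
\Gamma=m\sum_{i\in K}\big(h_K(y_i)-\BE_Y h_K(Y_i)\big)+m^2\sum_{\{i,j\}\subset K}\big(g(y_i-y_j)-\BE_Y g(Y_i-Y_j)\big).
\end{equation}
If the joint density is at most $\Theta|D|^{-|K|}$ and the new configuration always lies in $A$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\BE'\big[\one_A(y')e^{b(H(y)-H(y'))}\big]\ge\Theta^{-1}e^{b\Gamma}.
\end{equation}
In particular, if $|D|\le C$ and the $Y_i$ are independent with densities at most $C$, then
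\begin{equation}\label{eq:gainbound}
\Gamma\le\Lambda(D)+O\big(\nu(D)/\ell^2\big).
\end{equation}

Fix a smooth radial probability density $\eta$ that is positive exactly on $B(0,1)$. Put $\eta_s=s^{-d}\eta(\cdot/s)$, $g_s=(g*\eta_s)(0)$ and $u=h*\eta$. \emph{Smearing $K$ at scale $s$} is the relocation with independent $Y_i$ of density $\eta_s(\cdot-y_i)$. Since $g$ is superharmonic, $g*\eta_s*\eta_s\le g*\eta_s\le\min\{g,g_s\}$. Inside $W^4$, the gain of smearing therefore satisfies
\begin{equation}\label{eq:smear}
\Gamma\ge m^2\sum_{\{i,j\}\cap K\ne\emptyset}\big(g(y_i-y_j)-g_s\big)_+-Cs^2m|K|.
\end{equation}
For the same reason, if $m|K|\le C$, then on $W^3$
\begin{equation}\label{eq:super}
h_K\ge h_K*\eta-C\ge u-C.
\end{equation}
We fix $s_0$ so large that $g(x)-g_{s_0}\ge c\,(1+|g(x)|)$ for $|x|\le2$.

\begin{lemma}\label{lem:regular}
There is a constant $C_0$ such that w.h.p., for all $x,x'\in W^1$,
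\begin{gather}
\nu(B(x,1))\le C_0,\qquad m^2\sum_{i\ne j:\ y_i,y_j\in B(x,1)}|g(y_i-y_j)|\le C_0,\label{eq:reg1}\\
\nu(B(x,C_0))\ge1/C_0,\qquad |u(x)-u(x')|\le C_0\log(2+|x-x'|).\label{eq:reg2}
\end{gather}
\end{lemma}

\begin{proof}
Let $R_0=s_0+d+1$. By \eqref{eq:markov}, w.h.p.\ $\beta\Lambda(D)\le3$ for all sets $D=B(z,R_0)\cup B(z',R_0)$ with $z,z'\in\Z^d\cap W^3$. We work on this event.

Start from a unit ball of positive mass with centre in $W^2$. As long as possible, pass to a unit ball with more than twice the mass whose centre is within distance $2R_0$. This stops after at most $\log_2N=o(L)$ steps, at a ball of mass $M$, say. The lattice ball $D$ of radius $R_0$ around it has mass at most $CM$. Smear the particles of the final ball at scale $s_0$. By \eqref{eq:gainbound} and \eqref{eq:smear},
$$
cM(M-m)-CM\le3/\beta+CM.
$$
Thus $M\le C$, and all unit balls with centre in $W^2$ have bounded mass. Smearing the particles of an arbitrary such ball now gives the second bound in \eqref{eq:reg1}. It also follows that $|\Delta u|\le C$ on $W^2$.

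We have $\nabla h(L\,\cdot)=L\,\nabla(g*\mu_N+V)$. For small fixed $\varepsilon$, the convergence of $\mu_N$ thus implies that $\nabla(u*\eta_{\varepsilon L})/L\to0$ in probability, uniformly on $W^2$. The bound on $\Delta u$ gives $|u-u*\eta_{\varepsilon L}|\le C\varepsilon^2L^2$ on the balls $B(x,\delta L/2)$, $x\in W^1$. Hence, w.h.p., $u$ has oscillation $o(L^2)$ on all these balls.

Fix $x\in W^1$ and let $\varphi=u-c_1|\cdot-x|^2$ with $c_1=c_df_0/(4d)$. The maximum of $\varphi$ over $B(x,\delta L/2)$ is attained at a point $v$ with $|v-x|=o(L)$. From $\Delta\varphi(v)\le0$ we obtain $(\nu*\eta)(v)\ge f_0/2$. So the set $K$ of particles in $B(v,1)$ has mass $M\in[c,C]$. The function $\varphi(v)-\varphi$ is non-negative on $B(v,2)$, vanishes at $v$ and has bounded Laplacian. By Harnack's inequality it is bounded on $B(v,1)$. Since $\varphi(v)\ge u(x)$, it follows that
$$
u(y_i)\ge u(x)+c_1(|v-x|-1)_+^2-C,\qquad i\in K.
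$$
Relocate $K$ to independent points with density $\eta(\cdot-x')$. By \eqref{eq:gain}, \eqref{eq:gainbound} and \eqref{eq:super},
$$
M\big(u(x)-u(x')+c_1(|v-x|-1)_+^2\big)-C\log(2+|v-x'|)\le\Gamma\le C.
$$
The choice $x'=x$ shows that $|v-x|\le C$, which gives the first bound in \eqref{eq:reg2}. General $x'$, together with the symmetry in $x$ and $x'$, gives the second.
\end{proof}

We call a configuration \emph{regular} if it satisfies \eqref{eq:reg1} and \eqref{eq:reg2}. Every cell with nucleus in $W^0$ then lies within distance $C_0$ of its nucleus. The next lemma is deterministic.

\begin{lemma}\label{lem:limit}
Consider regular configurations along a sequence $N\to\infty$ and points $z_N$ at bounded distance from $W^0$. Take $z_N$ as the origin.
\begin{itemize}
\item[a)] For fixed $R$, the first and second derivatives of $Q=h-g*(\nu|_{B(0,R+2)})$ are bounded on $B(0,R)$, uniformly in $N$.
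\item[b)] Along a subsequence, $f(z_N/L)\to\lambda\ge f_{\min}$, $\nu\to\nu_\infty\ne0$ vaguely, and $h-u(0)\to h_\infty$ locally in $L^1$. The measure $\nu_\infty$ has locally finite energy, and
$$
\Delta h_\infty=c_d(\lambda-\nu_\infty),\qquad|(h_\infty*\eta)(x)|\le C_0\log(2+|x|).
$$
We choose $h_\infty$ to be locally the sum of a Coulomb potential and a $C^1$ function.
\item[c)] Along this subsequence, consider relocations in a fixed ball with independent $Y_i$ that have uniformly bounded densities $q_i$. Assume that $m\sum_{i\in K}\delta_{y_i}\to\kappa$ weakly and $m\sum_{i\in K}q_i\to q$ uniformly. Put $S_K=m^2\sum_{\{i,j\}\subset K}g(y_i-y_j)-\frac12I(\kappa)$. Then $\liminf S_K\ge0$ and
$$
\liminf(\Gamma-S_K)\ge\int h_\infty\,d(\kappa-q)-\tfrac12I(\kappa-q).
$$
\end{itemize}
\end{lemma}

\begin{proof}
By regularity, $Q*\eta$ has bounded oscillation on $B(0,R+1)$. Since $Q-U$ is harmonic in $B(0,R+2)$ and $U$ has bounded second derivatives, the same is true for $Q$. Interior estimates for harmonic functions give a). Part b) follows from a), \eqref{eq:reg1} and \eqref{eq:reg2} by compactness. Here and below we only use radii $R$ with $\nu_\infty(\partial B(0,R+2))=0$. Then $Q-u(0)$ converges in $C^1(B(0,R))$.

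For c), take $R$ large and write $h_K=g*\nu'+Q$, where $\nu'$ is a positive measure converging to $\nu_\infty|_{B(0,R+2)}-\kappa$. The constant $u(0)$ cancels in \eqref{eq:gain}. The terms of \eqref{eq:gain} that contain the $Y_i$ converge, because $g*q$ is continuous. In the remaining double sums we replace $g$ by $\min\{g,M\}$, pass to the limit and let $M\to\infty$. This gives $\liminf S_K\ge0$ and
$$
\liminf(\Gamma-S_K)\ge\int(h_\infty-g*\kappa)\,d(\kappa-q)+\tfrac12I(\kappa)-\tfrac12I(q),
$$
which is the stated bound.
\end{proof}

To produce extreme cells we use a one-sided form of the comparison of consecutive counts in \cite{PS}.

\begin{lemma}\label{lem:switch}
Let $D_z$, $z\in Z_N$, be disjoint balls with $|Z_N|\ge N^{1-o(1)}$, and let $A_z$ be an event determined by the particles in $D_z$. Fix $C,\varepsilon>0$. Call $z$ favourable if $n(D_z)\le C/m$ and some relocation in $D_z$ that always leads into $A_z$ satisfies $\Theta^{-1}e^{b\Gamma}\ge N^{-1+\varepsilon}$. If w.h.p.\ at least half of the $z$ are favourable, then $M=\sum_z\one_{A_z}\to\infty$ in probability.
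\end{lemma}

\begin{proof}
Fix $k$ and let $M_z=M-\one_{A_z}$. Apply \eqref{eq:swap} with $F(y,y')=\one_{A_z}(y')\one\{M_z\le k,\,n(D_z)\le C/m\}$ and sum over $K$. By \eqref{eq:jensen},
$$
N^{-1+\varepsilon}\,\BP(z\text{ favourable},\,M\le k)\le2^{C/m}\,\BP(A_z,\,M_z\le k).
$$
The sum over $z$ of the probabilities on the right is at most $k+1$. Hence the probability that $M\le k$ and half of the $z$ are favourable is at most $N^{-\varepsilon+o(1)}$.
\end{proof}

\subsection{Large inradii and circumscribed radii}\label{sec:large}

In this subsection the radii are listed in decreasing order. Put
$$
a=\frac{c_d\,\omega_d}{2d(d+2)},\qquad\alpha=\beta af_{\min}^2,
$$
and let $T_{N,j}=\alpha(2r_j)^{d+2}$ for inradii and $T_{N,j}=\alpha r_j^{d+2}$ for circumscribed radii.

\begin{theorem}\label{thm:large}
For all $d\ge2$, $\beta>0$ and $j\in\N$, we have $T_{N,j}/\log N\to1$ in probability. Moreover, $(T_{N,j})$ satisfies the hypothesis, and hence the conclusions (i)--(iii), of Theorem \ref{thm:crit}.
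\end{theorem}

Together, the two assertions give \eqref{eq:introlarge}. For the Ginibre ensemble, that is, $d=\beta=2$ and $V(x)=|x|^2/2$, one finds $\alpha=1/4$. The proof also shows that for inradii, w.h.p., no nucleus is discarded before the $j$-th one is retained. So $2r_j$ is then simply the $j$-th largest nearest neighbour distance in the window.

To each cell we attach an open ball. For inradii, it is centred at the nucleus and has the nearest neighbour on its boundary. For circumscribed radii, it is centred at the vertex of the cell farthest from the nucleus and has the nucleus on its boundary. Either ball contains at most one particle. In the coordinates of Subsection \ref{sec:reloc}, let $v_j$ be the $j$-th retained nucleus and $B(z_j,\rho_j)$ its ball. With $\rho_*=\alpha^{-1/(d+2)}$ we have $T_{N,j}=(\rho_j/\rho_*)^{d+2}\log N$.

We first identify the only possible equilibrium around a hole.

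\begin{lemma}\label{lem:rigid}
Let $(\lambda,\nu_\infty,h_\infty)$ be as in Lemma \ref{lem:limit}, and let $\rho\ge0$ satisfy $\nu_\infty(B(0,\rho))=0$. Assume that
\begin{equation}\label{eq:minimal}
\int h_\infty\,d(\kappa-q)\le\tfrac12I(\kappa-q)
\end{equation}
whenever $\kappa=\tau\nu_\infty|_B$, with $\tau\in(0,1)$ and $B$ a ball with $\nu_\infty(\partial B)=0$, and $q$ is the uniform measure of the same mass on a closed ball $B'\subset\{|x|>\rho\}$. Then, up to an additive constant in $h_\infty$,
\begin{equation}\label{eq:profile}
h_\infty(x)=-\frac{c_d\lambda}{2d}(\rho^2-|x|^2)_+,\qquad\nu_\infty=\lambda\one\{|x|>\rho\}\,dx+\sigma,
\end{equation}
where $\sigma$ is the uniform measure of mass $\lambda\omega_d\rho^d$ on the sphere $\{|x|=\rho\}$.
\end{lemma}

\begin{proof}
Letting $\tau\to0$ shows that the $\nu_\infty$-mean of $h_\infty$ over $B$ is at most its Lebesgue mean over $B'$. Since $\nu_\infty\ne0$, the essential infimum of $h_\infty$ on $\{|x|>\rho\}$ is finite, and we normalize it to be $0$. Then $h_\infty\le0$ holds $\nu_\infty$-almost everywhere, and by lower semicontinuity on all of $\operatorname{supp}\nu_\infty$.

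The mean of $h_\infty$ over $B(x,s)$ is at most $h_\infty(x)+Cs^2$. Together with lower semicontinuity, this shows that every point where $h_\infty$ is finite is a Lebesgue point. Hence $h_\infty\ge0$ everywhere on $\{|x|\ge\rho\}$. It follows that $h_\infty$ is bounded from below, and that $h_\infty\ge-\zeta(\varepsilon)$ on $\{|x|\ge\rho-2\varepsilon\}$, where $\zeta(\varepsilon)\downarrow0$ as $\varepsilon\downarrow0$.

Fix $x\in\R^d$ and $\varepsilon<1/2$. Since $h_\infty$ is bounded from below and $h_\infty*\eta$ grows at most logarithmically, so does $h_\infty*\eta_\varepsilon$. Thus $h_\infty*\eta_\varepsilon-\frac{c_d\lambda}{4d}|\cdot-x|^2$ attains its maximum at some point $v$. Its Laplacian is non-positive there, so that $(\nu_\infty*\eta_\varepsilon)(v)>0$. Choose $v'\in\operatorname{supp}\nu_\infty$ with $|v-v'|<\varepsilon$. Then
$$
(h_\infty*\eta_\varepsilon)(x)\le(h_\infty*\eta_\varepsilon)(v)\le\frac{C}{\varepsilon^d}\int_{B(v',2\varepsilon)}\big(h_\infty+\zeta(\varepsilon)\big)\le C\big(\varepsilon^2+\zeta(\varepsilon)\big).
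$$
Letting $\varepsilon\to0$ gives $h_\infty\le0$ everywhere. Therefore $h_\infty$ vanishes on $\{|x|\ge\rho\}$ and is continuous at the sphere. Inside the ball it solves $\Delta h_\infty=c_d\lambda$. This determines $h_\infty$, and with it $\nu_\infty$.
\end{proof}

By Newton's theorem, the function in \eqref{eq:profile} is the potential of the neutral charge $\sigma-\lambda\one_{B(0,\rho)}dx$. Integrating it against this charge gives
\begin{equation}\label{eq:holecost}
\tfrac12I\big(\sigma-\lambda\one_{B(0,\rho)}dx\big)=a\lambda^2\rho^{d+2}.
\end{equation}
Note also that every $\kappa$ in Lemma \ref{lem:rigid} is a limit as in Lemma \ref{lem:limit} c). Suitable sets $K$ are obtained by keeping each particle in $B$ with probability $\tau$.

\begin{lemma}\label{lem:lower}
For $k\in\N$ and $0<\rho<\rho_*$, w.h.p.\ $\rho_k\ge\rho$.
\end{lemma}

\begin{proof}
By \eqref{eq:holecost} and continuity, we can choose $\varepsilon>0$, radii $\rho<\rho'<\rho''$ and a closed ball $W'$ in the interior of $W$ such that
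$$
\tfrac\beta2I(\kappa-q)\le1-3\varepsilon\qquad\text{for all }\lambda\in f(W').
$$
Here $\kappa=\lambda\one_{B(0,\rho')}dx$, and $q$ is the uniform measure of the same mass on $B(0,\rho'')\setminus B(0,\rho')$. Let $Z_N$ consist of the points in $LW'$ of a lattice with large fixed spacing, and let $D_z=B(z,\rho'')$.

For circumscribed radii, let $A_z$ be the event that $B(z,\rho')$ is empty. We relocate the particles of this ball to independent uniform points of $D_z\setminus B(z,\rho')$. For inradii, let $A_z$ be the event that $B(z,\rho')$ contains exactly one particle and that it lies in $B(z,\rho'-\rho)$. We use the same relocation, except that one particle is placed uniformly in $B(z,\rho'-\rho)$. For regular configurations, $\Theta=N^{o(1)}$.

We claim that there is an $R$ such that, for large $N$, regularity and $\Lambda(B(z,R))\le1/R$ imply that this relocation exists and satisfies $\beta\Gamma\ge-1+2\varepsilon$. Otherwise, choose counterexamples with $R\to\infty$ so slowly that the error term in \eqref{eq:gainbound} tends to zero. By Lemma \ref{lem:limit} c), every limit satisfies the hypothesis of Lemma \ref{lem:rigid} with radius $0$. Hence $h_\infty$ is constant and $\nu_\infty=\lambda\,dx$. A second application of Lemma \ref{lem:limit} c) gives $\liminf\beta\Gamma\ge-1+3\varepsilon$, a contradiction.

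By \eqref{eq:markov} and Markov's inequality, w.h.p.\ half of the $z$ are therefore favourable. By Lemma \ref{lem:switch}, w.h.p.\ at least $k$ of the events $A_z$ occur. Each of them yields a cell near $z$ whose ball has radius at least $\rho$, and hence a retained nucleus with this property at bounded distance from $z$. These nuclei are distinct if the lattice spacing is large.
\end{proof}

Let $\chi$ be a smooth compactly supported function that equals $1$ on $B(0,3\rho_*)$, and put $\psi_j(x)=\chi(x-v_j)(x-v_j)$. Let $H_j'$ be the derivative of $H((y_i+t\psi_j(y_i))_i)$ at $t=0$.

\begin{lemma}\label{lem:top}
For $k\in\N$ there are events $G_N$ of regular configurations with $\BP(G_N)\to1$ such that the following holds for every sequence of configurations in $G_N$ and every $j\le k$. We have $\rho_j\to\rho_*$ and $\operatorname{dist}(z_j,\partial W^0)\to\infty$. Seen from $z_j$, the measure $\nu$ converges to the measure in \eqref{eq:profile} with $\lambda=f_{\min}$ and $\rho=\rho_*$. Finally, $H_j'\to(d+2)/\beta$.
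\end{lemma}

\begin{proof}
\emph{Step 1: no energy can be gained outside the largest holes.} We consider tuples $J$ of distinct labels, with two entries for inradii and $d+1$ entries for circumscribed radii. Let $B_J=B(z_J,\rho_J)$ be, respectively, the ball around the first particle with the second on its boundary, or the circumball. Call $J$ \emph{admissible} if its first particle is in $W^0$, $\rho_J\le2C_0$, and $B_J$ contains no particle outside $J$.

Fix $R$ and put $S=R+20C_0$. Call an admissible $J$ \emph{leading} if $n(B(z_J,2S))\le\log N$ and there are no $k$ admissible tuples with radii at least $\rho_J$ whose centres have distance more than $S$ from each other and from $z_J$. At most $k$ leading tuples can have centres at mutual distance more than $S$. Hence there are never more than $k(\log N)^{d+1}$ leading tuples.

Let $D_J=B(z_J,R)\setminus B_J$, and define $\Lambda_J$ like $\Lambda(D_J)$ but using only particles outside $J$. Moving these particles within $D_J$ does not affect the event that $J$ is leading. Thus \eqref{eq:markov} applies conditionally on $y_J$, and
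$$
\BP(\beta\Lambda_J>\varepsilon\text{ for some leading }J)\le N^{-\varepsilon}k(\log N)^{d+1}\to0.
$$

In a regular configuration and for large $N$, the ball $B(z_j,\rho_j)$, $j\le k$, almost surely belongs to a leading tuple. Indeed, disjoint tuples almost surely have different radii. An admissible tuple with radius larger than $\rho_j$ starts with a nucleus that is processed before $v_j$. Its centre is therefore within distance $6C_0$ of one of $v_1,\dots,v_{j-1}$.

\emph{Step 2: the limit.} By a diagonal argument we find $G_N$ such that, along every sequence of configurations in $G_N$, Lemma \ref{lem:lower}, \eqref{eq:sharp} and the bound $\beta\Lambda_J\le\varepsilon$ hold eventually for all fixed $\rho<\rho_*$, $R\in\N$ and $\varepsilon>0$. Take $z_j$ as the origin. From any subsequence, extract one as in Lemma \ref{lem:limit} along which also $\rho_j\to\rho\ge\rho_*$ and $v_j\to v$. Step 1, \eqref{eq:gainbound} and Lemma \ref{lem:limit} c) give \eqref{eq:minimal}, since the particles of $J$ have vanishing mass. So \eqref{eq:profile} holds.

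Now fix a large $R$ and relocate the set $K$ of all particles in $B(0,R+2)$ uniformly in this ball. This fills the hole. By \eqref{eq:sharp}, Lemma \ref{lem:limit} c) and \eqref{eq:holecost},
$$
1\ge\limsup\beta\Gamma\ge\beta a\lambda^2\rho^{d+2}+\beta\limsup S_K.
$$
But $\beta a\lambda^2\rho^{d+2}\ge\alpha\rho_*^{d+2}=1$ and $\liminf S_K\ge0$. Hence $\lambda=f_{\min}$, $\rho=\rho_*$ and $S_K\to0$. The first case of \eqref{eq:sharp} shows in the same way that $z_j$ cannot stay at bounded distance from $\partial W^0$.

\emph{Step 3: the derivative.} With $Q$ from Lemma \ref{lem:limit} a),
$$
H_j'=m^2\sum_{\{i,l\}\subset K}\nabla g(y_i-y_l)\cdot\big(\psi_j(y_i)-\psi_j(y_l)\big)+m\sum_{i\in K}\nabla Q(y_i)\cdot\psi_j(y_i).
$$
The summands of the first sum are bounded by $C|y_i-y_l|^{2-d}$. From $S_K\to0$ we obtain
$$
\lim_{M\to\infty}\limsup_N\,m^2\sum_{\{i,l\}\subset K}(g(y_i-y_l)-M)_+=0.
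$$
So pairs close to the diagonal are negligible, and we may pass to the limit. Write $\psi=\lim\psi_j$ and separate the surface part $\sigma$ of $\nu_\infty$. The limit of $H_j'$ is
$$
\frac12\iint\nabla g(x-x')\cdot(x-x')\,\sigma(dx)\sigma(dx')+\int\psi\cdot\nabla(h_\infty-g*\sigma)\,d\sigma+\lambda\int_{|x|>\rho}\psi\cdot\nabla h_\infty\,dx.
$$
The last term vanishes. Put $M=\lambda\omega_d\rho^d$. Since $x\cdot\nabla g(x)=-\frac{c_d}{d\omega_d}|x|^{2-d}$, the first term equals $-c_dM^2\rho^{2-d}/(2d\omega_d)=-c_d\lambda\rho^2M/(2d)$. The function $h_\infty-g*\sigma$ is $C^1$, and its gradient on the closed ball is $c_d\lambda x/d$. As $\psi(x)=x-v$ on the sphere, the second term equals $c_d\lambda\rho^2M/d$. The sum is $c_d\lambda\rho^2M/(2d)=(d+2)a\lambda^2\rho^{d+2}=(d+2)/\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Lemma \ref{lem:top} gives $T_{N,j}/\log N\to1$. Fix $k$ and $s\in\R^k$, and take the events $G_N$ of that lemma for $k+1$. All estimates below are uniform on $G_N$.

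Call a cell large if its ball has radius at least $\rho_*/2$. The measure in \eqref{eq:profile} charges every open set outside the hole. Hence a large cell at bounded distance from $v_j$, $j\le k+1$, has its ball inside $B(z_j,\rho_*+o(1))$. For inradii, this forces its nucleus to be $v_j$. For circumscribed radii, the nucleus is within distance $2\rho_*+o(1)$ of $v_j$, so the two cannot both be retained. It follows that the mutual distances of $v_1,\dots,v_{k+1}$ tend to infinity, and that $v_j$ is processed first among the large cells near it. In particular, $\rho_1>\dots>\rho_{k+1}$ after removing a null set from $G_N$.

Define $t_j$ by $T_{N,j}(1+t_j)^{d+2}=T_{N,j}+s_j$, so that
$$
t_j=\frac{s_j+o(1)}{(d+2)\log N}.
$$
Let $\Phi_N$ apply the diffeomorphism $x\mapsto x+\sum_{j\le k}t_j\psi_j(x)$ to all particles. The displacements tend to zero, so the balls of large cells near $v_j$ still lie in $B(z_j,\rho_*+o(1))$ afterwards. On this set the map is the dilation by $1+t_j$ about $v_j$, and the set is far from $\partial W^0$. Thus the radii of these cells are multiplied by $1+t_j$, and $v_j$ still precedes and discards the others. Cells far from $v_1,\dots,v_k$ do not change. On the domain specified in Theorem \ref{thm:crit}, the first $k+1$ retained nuclei are therefore the same as before, and \eqref{eq:shift} holds. The $v_j$ and $t_j$ can be read off from the image, so $\Phi_N$ is injective.

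By \eqref{eq:reg1} and Lemma \ref{lem:limit} a), the second derivatives of the energy with respect to $(t_1,\dots,t_k)$ are bounded near $0$, since a pair of particles contributes at most $Cm^2|y_i-y_l|^{2-d}$. Lemma \ref{lem:top} now gives
$$
b\big(H(\Phi_Ny)-H(y)\big)=b\sum_jt_jH_j'+O(1/\log N)=s_1+\dots+s_k+o(1).
$$

It remains to find the change of volume. Fix the labels of the tuples that define the $k$ balls. Within a tuple, the nucleus stays fixed. The positions of the other particles relative to it form a vector in some $\R^e$, and the radius $\rho$ of the ball is homogeneous of degree one in this vector. The vector is dilated so that $\rho$ becomes a function $\rho'$ of $\rho$. In polar coordinates one sees that volume changes by the factor
\begin{equation}\label{eq:polar}
(\rho'/\rho)^{e-1}\,d\rho'/d\rho,
\end{equation}
which is $1+o(1)$ here. Given the tuples, $O(1/m)$ other particles are moved by a diffeomorphism with Jacobian $1+O(1/\log N)$. Since $1/m=o(\log N)$, the total factor is $1+o(1)$. Remark \ref{rem:jac} completes the proof.
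\end{proof}

\subsection{Small inradii and circumscribed radii}\label{sec:small}

Now the radii are listed in increasing order. For $d=2$, let $p=2$ for inradii and $p=4$ for circumscribed radii, and put
$$
\gamma=2(p-1)+\beta\binom p2,\qquad T_{N,j}=\gamma\log(1/r_j).
$$
For $d\ge3$, let $e_*$ be the infimum of $\sum_{i<j}g(w_i-w_j)$ over all finite configurations in which the cell of $w_1$ has radius at most $1$, and put
$$
T_{N,j}=\beta e_*r_j^{2-d}.
$$
We have $e_*=2^{2-d}$ for inradii and $2^{2-d}\le e_*<\infty$ for circumscribed radii.

\begin{theorem}\label{thm:small}
For all $d\ge2$, $\beta>0$ and $j\in\N$, we have $T_{N,j}/\log N\to1$ in probability. Moreover, $(T_{N,j})$ satisfies the hypothesis, and hence the conclusions (i)--(iii), of Theorem \ref{thm:crit}.
\end{theorem}

This gives \eqref{eq:introsmall}. For inradii, the next lemma shows that $2r_j$ is w.h.p.\ the $j$-th smallest distance between particles in the window. For example, in the plane the ratio of the two smallest distances has the limiting distribution function $x^{2+\beta}$, $0\le x\le1$.

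We return to the coordinates of Subsection \ref{sec:reloc}. Let $v_j$ be the $j$-th retained nucleus, and now put $\rho_j=r_j/\ell$. The \emph{cluster} of a cell of radius $\rho$ is the set of particles at distance at most $2\rho$ from its nucleus. Deleting particles outside the cluster does not change the radius. Let $K_j$ be the cluster of $v_j$.

\begin{lemma}\label{lem:cluster}
For $k\in\N$ there are events $G_N$ of regular configurations with $\BP(G_N)\to1$ on which, uniformly for $j\le k$, $T_{N,j}=(1+o(1))\log N$, $\operatorname{dist}(v_j,\partial W^0)\ge1$, and the following holds.
\begin{itemize}
\item[a)] If $d=2$, there is a $c>0$ such that, with $t=N^{-c}$, we have $\rho_k\le t$, $|K_j|=p$, and no particle outside $K_j$ lies in $B(v_j,\sqrt t)$.
\item[b)] If $d\ge3$, then $|K_j|\le C$,
$$
bm^2\sum_{\{i,l\}\subset K_j}g(y_i-y_l)=(1+o(1))T_{N,j},\qquad m^2\sum_{i\notin K_j:\,|y_i-v_j|\le1}g(y_i-v_j)=o(1).
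$$
\end{itemize}
\end{lemma}

\begin{proof}
We begin with the lower bound for $T_{N,k}$. Fix a small $\varepsilon>0$. Choose a non-empty bounded open set $O$ of configurations $(w_1=0,w_2,\dots,w_p)$ in which the cell of $w_1$ has radius at most $1$ and all mutual distances are at least $c$. For $d\ge3$, choose $p$ and $O$ so that in addition $\sum_{i<j}g(w_i-w_j)\le e_*+\varepsilon$ on $O$.

Let $D_z=B(z,R)$ be $N^{1-o(1)}$ well-separated balls in $W^0$, with $R$ so large that each contains at least $p$ particles in a regular configuration. For small $t$, relocate $p$ particles of $D_z$ to $Y+tw_i$, where $Y$ has density $\eta(\cdot-z)$ and $w$ is independent and uniform on $O$. This leads into the event $A_z$ that $D_z$ contains a translate of a configuration in $tO$. We have $\Theta\le Ct^{-d(p-1)}$. By \eqref{eq:gain}, \eqref{eq:super} and \eqref{eq:reg2},
$$
\Gamma\ge-m^2\sup_{w\in O}\sum_{i<j}g(tw_i-tw_j)-Cm.
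$$
Choose $t$ by $t^\gamma=N^{-1+2\varepsilon}$ if $d=2$, and by $\beta m^2(e_*+\varepsilon)t^{2-d}=1-2\varepsilon$ if $d\ge3$. In both cases $\Theta^{-1}e^{b\Gamma}\ge N^{-1+2\varepsilon-o(1)}$. By Lemma \ref{lem:switch}, w.h.p.\ at least $k$ of the events $A_z$ occur, so that $\rho_k\le t$. As $\varepsilon$ is arbitrary, w.h.p.
\begin{equation}\label{eq:smalllower}
T_{N,k}\ge(1-o(1))\log N.
\end{equation}

Let $d=2$, so that every cluster of finite radius has at least $p$ particles. For $z\in\Z^2\cap W^1$ and $t<1$ let $D=B(z,5)$. Let $A\subset D^p$ be the set of $p$-tuples that lie within distance $2t$ of one of their members, this member being in $B(z,1)$. Then $|A|\le Ct^{2(p-1)}$. If $y_K\in A$, smearing $K$ at scale $1$ and using \eqref{eq:jensen} and \eqref{eq:smear} gives
$$
\BE'e^{b(H(y)-H(y'))}\ge t^{-\beta\binom p2}N^{-o(1)}.
$$
Apply \eqref{eq:swap} with $F(y,y')=\one\{y_K\in A,\,n(D)\le\log N\}$ and sum over $K$. We find that the probability of a regular configuration containing such a tuple is at most $t^\gamma N^{o(1)}$. If we require a further particle within distance $\sqrt t$, the same argument with $p+1$ particles gives $t^{\gamma+1}N^{o(1)}$.

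There are $O(N)$ points $z$, of which $O(\sqrt N)$ are within distance $2$ of $\partial W^0$. Taking $t^\gamma=N^{-1-\varepsilon}$ gives the upper bound for $T_{N,1}$. Taking $t^\gamma=N^{-1+\varepsilon}$ with $\varepsilon$ small and using \eqref{eq:smalllower} gives a) and the claim about the boundary.

Let $d\ge3$. By \eqref{eq:smalllower} and the definition of $e_*$,
\begin{equation}\label{eq:clusterenergy}
\beta m^2\sum_{\{i,l\}\subset K_j}g(y_i-y_l)\ge\beta m^2e_*\rho_j^{2-d}=\frac{T_{N,j}}{\log N}\ge1-o(1).
\end{equation}
In particular, $\rho_j\to0$ and $m^2\rho_j^{2-d}\ge c$. Together with \eqref{eq:reg1}, this shows that $|K_j|\le C$. Smear $K_j$ at scale $s_0$. By \eqref{eq:sharp}, \eqref{eq:gainbound} and \eqref{eq:smear},
$$
\beta m^2\sum_{\{i,l\}\subset K_j}g(y_i-y_l)+c\,m^2\sum_{i\notin K_j:\,|y_i-v_j|\le1}g(y_i-v_j)\le1+o(1).
$$
If $v_j$ is within distance $1$ of $\partial W^0$, the right-hand side improves to $1-1/d+o(1)$. Comparison with \eqref{eq:clusterenergy} proves all remaining claims.
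\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
The law of large numbers is part of Lemma \ref{lem:cluster}. Fix $k$ and $s\in\R^k$, and take the events $G_N$ of that lemma for $k+1$. On $G_N$, the distance from $K_j$ to the remaining particles, divided by $\rho_{k+1}$, tends to infinity. For $d\ge3$ this follows from b) and $m^2\rho_{k+1}^{2-d}\ge c$. Hence the clusters $K_1,\dots,K_{k+1}$ are disjoint, and their radii are distinct outside a null set. Moreover, $v_j$ is processed first among the nuclei in $K_j$, and all of these lie in $W^0$.

Let $\Phi_N$ dilate each $K_j$, $j\le k$, about $v_j$ by the factor $\theta_j$ that increases $T_{N,j}$ by $s_j$. Thus $\theta_j=e^{-s_j/\gamma}$ for $d=2$, and $\theta_j^{2-d}=1+s_j/T_{N,j}$ for $d\ge3$. Both before and after this map, a cell of radius at most $\rho_{k+1}$ has its cluster either inside one of $K_1,\dots,K_k$ or disjoint from all of them. In the first case it is preceded and discarded by the corresponding $v_j$, unless it is the cell of $v_j$. In the second case its radius does not change. This proves \eqref{eq:shift}. Since $v_j$, $K_j$ and $\theta_j$ can be read off from the image, $\Phi_N$ is injective.

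The interaction of $K_j$ with the rest of the system changes negligibly. Indeed, Lemma \ref{lem:limit} a) shows that throughout the motion, at the particles of $K_j$,
$$
|\nabla h_{K_j}|\le C+Cm\sum_{i\notin K_j:\,|y_i-v_j|\le1}|y_i-v_j|^{1-d}.
$$
For $d=2$ the displacements are $O(t)$, so the resulting change of $bH$ is $O(bm\sqrt t)=o(1)$. For $d\ge3$ they are $O(\rho_j/\log N)$. Since $|y_i-v_j|\ge\rho_j$, the change of $bH$ is at most
$$
Cm\rho_j+Cm^2\sum_{i\notin K_j:\,|y_i-v_j|\le1}g(y_i-v_j)=o(1).
$$

It remains to account for the pairs inside $K_j$ and for the volume factor \eqref{eq:polar}, where now $e=d(|K_j|-1)$. For $d=2$, together they multiply the density by
$$
\theta_j^{\beta\binom p2}\,\theta_j^{2(p-1)}=\theta_j^\gamma=e^{-s_j}.
$$
For $d\ge3$, the volume factor is $1+o(1)$. By Lemma \ref{lem:cluster} b), the pairs inside $K_j$ increase $bH$ by $(1+o(1))T_{N,j}(\theta_j^{2-d}-1)=s_j+o(1)$. In both cases Remark \ref{rem:jac} yields \eqref{eq:cost}.
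\end{proof}

\end{document}
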